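\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator*{\esup}{ess\,sup}
\def\e{\varepsilon}\def\R{\mathbb R}\def\hp{\hat p}\def\hq{\hat q}
\def\dt{\partial_t}\def\nx{\nabla_x}\def\ls{\lesssim}\def\ud{\,\mathrm d}
\def\m{\mathbf M}\def\pk{\mathbf P}\def\dd{\mathcal D}\def\ee{\mathcal E}
\def\hh{\mathcal H}\def\nn{\mathcal N}\def\en{\mathfrak e}\def\fa{\mathfrak a}
\def\oo{\mathfrak o}\def\sg{\mathsf g}\def\sw{\mathsf w}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Global Euler-Maxwell Limit for Weak Solutions]{Euler-Maxwell Limit for All Time and All Weak Solutions of the Relativistic Vlasov-Maxwell-Landau System}
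\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The relativistic Vlasov-Maxwell-Landau (r-VML) system governs an electron gas with Coulomb collisions. Its Euler-Maxwell limit is known for prepared smooth solutions near equilibrium, up to time $\e^{-1/3}$, where $\e$ is the Knudsen number. We prove the limit for every family of weak solutions whose initial relative entropy tends to zero, with no smallness condition on the fluid. If the fluid solution scatters, as the global irrotational solutions do, the convergence holds in uniformly local norms on the whole half-line $t\geq0$. In the energy norm it holds exactly for $t=o(\e^{-1})$, and it holds for all time once the plasma waves are damped at their Navier-Stokes rates. For arbitrary data of bounded entropy, we derive the same damping law in the weak topology without assuming that a smooth fluid solution exists.
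\end{abstract}

\maketitle

\section{Introduction}

\subsection{Relativistic Vlasov-Maxwell-Landau System}

Hot electrons in a fixed ion background are described kinetically by the r-VML system and macroscopically by the relativistic Euler-Maxwell system. Small irrotational flows of this fluid never form shocks, so one may ask whether the first model converges to the second for all time. Ouyang-Wu-Xiao \cite{OWX} proved convergence on $[0,\e^{-1/3}]$ for smooth solutions given by a Hilbert expansion. In this paper we prove it on $[0,\infty)$, for all weak solutions.

We set the speed of light, the elementary charge, Boltzmann's constant and the temperature at infinity equal to $1$, and absorb the factor $4\pi$ into the density. The electron mass $m>0$ and the ion density $\bar n>0$ are arbitrary. Write $p^0=\sqrt{m^2+|p|^2}$ and $\hp=p/p^0$. The r-VML system for $F(t,x,p)\geq0$, with $x,p\in\R^3$, reads
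\begin{gather}
\dt F+\hp\cdot\nx F-(E+\hp\times B)\cdot\nabla_pF=\frac1\e\mathcal C[F,F],\label{vml}\\
\dt E-\nx\times B=j,\quad \dt B+\nx\times E=0,\quad \nx\cdot E=\bar n-\rho,\quad\nx\cdot B=0,\label{max}
\end{gather}
where $\rho=\int F\ud p$ and $j=\int\hp F\ud p$. The collision operator is
\[
\mathcal C[f,g]=\nabla_p\cdot\int_{\R^3}\Phi(p,q)\big[\nabla f(p)g(q)-f(p)\nabla g(q)\big]\ud q,\qquad \Phi=\frac{\Lambda}{p^0q^0}S,
\]
with $\kappa=m^{-2}(p^0q^0-p\cdot q)$ and
\[
\Lambda=\kappa^2(\kappa^2-1)^{-3/2},\qquad S=m^2(\kappa^2-1)I-p\otimes p-q\otimes q+\kappa(p\otimes q+q\otimes p).
\]

Let $\mu$ be the multiple of $e^{-p^0}$ with integral $\bar n$, and let $\nn=\operatorname{span}\{1,p,p^0\}$. The local Maxwellians are
\begin{equation}\label{mw}
\m=\mu e^w,\qquad w=a+b\cdot p+cp^0\in\nn,\qquad |b|<1-c.
\end{equation}
Here $(1-c,b)$ is the four-velocity divided by the temperature. The relativistic Euler-Maxwell system for $U=(w,E,B)$ consists of \eqref{max} with $F=\m$ and
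\begin{equation}\label{em}
\int_{\R^3}\varphi\,\big\{\dt+\hp\cdot\nx-(E+\hp\times B)\cdot\nabla_p\big\}\m\ud p=0\qquad\text{for all }\varphi\in\nn.
\end{equation}
We call a solution on $[0,t_*)$ \emph{regular} if it is $C^1$, if $w$ stays in a compact subset of $\{|b|<1-c\}$, and if $\|U(t)\|_{H^1\cap W^{1,\infty}}$ is locally bounded in $t$. The following result supplies global examples and is not used in our proofs.

\begin{theorem}[Guo-Ionescu-Pausader \cite{GIP}; see {\cite[Theorem 1.1]{OWX}}]\label{gip}
Sufficiently small, smooth and localized isentropic irrotational data generate a global regular solution with $\|U(t)\|_{H^3}+(1+t)^{101/100}\|U(t)\|_{W^{1,\infty}}\ls1$.
\end{theorem}

We compare $U$ with a weak solution $(F^\e,E^\e,B^\e)$ of \eqref{vml}--\eqref{max} in the sense of Definition \ref{weak}. Such solutions exist globally for all data of finite entropy (Proposition \ref{exist}). Set
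\begin{gather*}
h(F|\m)=\int_{\R^3}\Big(F\log\frac F\m-F+\m\Big)\ud p,\\
\mathfrak h^\e=h(F^\e|\m)+\tfrac12|E^\e-E|^2+\tfrac12|B^\e-B|^2,\qquad H^\e(t)=\int_{\R^3}\mathfrak h^\e\ud x.
\end{gather*}
The entropy dissipation is
\[
\dd(F)=2\iint\Big|\Phi^{1/2}(\nabla_p-\nabla_q)\sqrt{F(p)F(q)}\Big|^2\ud p\ud q.
\]
The derivative is taken in distributions on $\{p\neq q\}$, and $\dd(F)=\infty$ if the result is not in $L^2$.

\begin{theorem}\label{local}
Let $U$ be a regular solution on $[0,t_*)$, of any size. Every weak solution satisfies, for a.e. $t<t_*$,
\begin{equation}\label{rate}
H^\e(t)+\frac1\e\int_0^t\!\!\int\dd(F^\e)\leq C\exp\Big(C\int_0^t\|U\|_{W^{1,\infty}}\Big)\Big(H^\e(0)+\e\int_0^t\|U\|_{H^1}^2\Big),
\end{equation}
where $C$ depends only on $m$, $\bar n$ and the range of $w$.
\end{theorem}

For long times we use the energy space $\mathcal X=L^2(\mathrm dx\,\mu\,\mathrm dp)\times L^2(\mathrm dx)\times L^2(\mathrm dx)$, with norm $\|\cdot\|$, and the fluctuations
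\[
X^\e=\big(2(\sqrt{F^\e/\mu}-1),E^\e,B^\e\big),\qquad X_U=\big(2(\sqrt{\m/\mu}-1),E,B\big).
\]
Three Fourier multipliers are defined in Section \ref{s-lin}. The skew-adjoint operator $A$ is the linearization of the Euler-Maxwell system. The projection $\Pi$ selects its Langmuir and electromagnetic waves. The non-negative operator $\gamma$ gives their Navier-Stokes damping rates, computed from the Landau operator. A global regular solution \emph{scatters} if $\|U(t)-e^{tA}U_+\|\to0$ as $t\to\infty$ for some $U_+=\Pi U_+$. By Lemma \ref{scat}, all solutions in Theorem \ref{gip} scatter. Our main result is the following.

\begin{theorem}\label{main}
Let $U$ be a global regular solution which scatters to $U_+$. Let $(F^\e,E^\e,B^\e)$ be any weak solutions with $H^\e(0)\to0$. Then, as $\e\to0$,
\begin{gather}
\esup_{t\geq0}\ \sup_{y\in\R^3}\int_{|x-y|<1}\mathfrak h^\e(t,x)\ud x\to0,\label{m1}\\
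\esup_{t\geq0}\big\|X^\e(t)-e^{-\e t\gamma}X_U(t)\big\|\to0,\label{m2}\\
\sup_{t\geq0}\Big|\frac1\e\int_0^t\!\!\int\dd(F^\e)-\frac12\Big(\|U_+\|^2-\|e^{-\e t\gamma}U_+\|^2\Big)\Big|\to0.\label{m3}
\end{gather}
If $U_+\neq0$, then $\esup_{t\leq t_\e}\|X^\e(t)-X_U(t)\|\to0$ if and only if $\e t_\e\to0$.
\end{theorem}

The damping law persists when there is no regular fluid solution, for example after shocks have formed.

\begin{theorem}\label{rad}
Consider any sequence of weak solutions with $\e\to0$ whose initial entropies \eqref{e0} are bounded. There are a subsequence, an element $U_+=\Pi U_+$ of $\mathcal X$ and null sets $N_\e\subset[0,\infty)$ with the following property. If $t_\e\notin N_\e$, $t_\e\to\infty$ and $\e t_\e\to\tau\in[0,\infty)$, then
\[
e^{-t_\e A}\,\Pi X^\e(t_\e)\rightharpoonup e^{-\tau\gamma}U_+\qquad\text{weakly in }\mathcal X.
\]
\end{theorem}

\begin{remark}
The kinetic data in Theorem \ref{main} may be unbounded, may contain vacuum and need not be irrotational. No rate is required of $H^\e(0)$. On the other hand, our norms are weaker than the $H^2$ norm of \cite{OWX}, and Theorem \ref{main} gives no rate. We do not prove that weak solutions are unique or smooth.
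\end{remark}

\subsection{Relativistic Landau Equation}

Deleting the fields from \eqref{vml} gives the relativistic Landau (r-LAN) equation, and deleting them from \eqref{em} gives the relativistic Euler equations. For this pair, the limit was obtained in \cite{OWX} for small flows, on a time interval restricted by the size of their gradients.

\begin{theorem}\label{lan}
The r-LAN equation has a global weak solution whenever $\int h(F_0|\mu)\ud x<\infty$. Every weak solution satisfies \eqref{rate} on the whole lifespan of every regular solution of the relativistic Euler equations.
\end{theorem}

\subsection{Background and Literature}

One approach to the hydrodynamic limits in Hilbert's sixth problem builds smooth kinetic solutions around a given flow. It goes back to Caflisch \cite{Caf}. It was extended to the Vlasov-Poisson-Boltzmann system by Guo-Jang \cite{GJ}, to the relativistic Boltzmann equation by Speck-Strain \cite{SS}, and to the relativistic Vlasov-Maxwell-Boltzmann system by Guo-Xiao \cite{GX} and Wang-Xiong-Zhang \cite{WXZ}. The work closest to ours is Ouyang-Wu-Xiao \cite{OWX}. Non-relativistic Euler-Maxwell limits are due to Duan-Yang-Yu \cite{DYY} and Lei-Liu-Xiao-Zhao \cite{LLXZ}. For each $\e$, these results cover a bounded time interval. At the fluid level, Rousset-Sun \cite{RS} proved global stability for the Navier-Stokes-Poisson system uniformly in the viscosity, when the vorticity is of the order of the viscosity.

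A second approach, begun by Bardos-Golse-Levermore \cite{BGL}, treats all weak solutions. It has led to incompressible limits in Lions-Masmoudi \cite{LM}, Golse-Saint-Raymond \cite{GSR} and, for plasmas, Ars\'enio-Saint-Raymond \cite{ASR}. For compressible limits, the control of large velocities is a basic obstacle \cite{SR}. The relative entropy method is due to Dafermos \cite{Daf} and Yau \cite{Yau}, and Olla-Varadhan-Yau \cite{OVY} avoided this obstacle for particle systems by using a kinetic energy with bounded velocities. We rely on $|\hp|<1$ in the same way, so our proof does not cover the non-relativistic system. A modulated electromagnetic energy appears in Puel-Saint-Raymond \cite{PSR}, and dissipation averaged over fast waves in Jiang-Levermore \cite{JL}.

Our weak solutions are modeled on the renormalized solutions with defect measure of Villani \cite{Vil} and Alexandre-Villani \cite{AV}. Their construction follows the compactness argument of Lions \cite{Lio} and \cite{Vil}. The linearized relativistic Landau operator was studied by Lemou \cite{Lem} and Strain-Guo \cite{SG}. Lemma \ref{diss} adapts an idea of Desvillettes \cite{Des}, which Strain-Taskovi\'c \cite{ST} carried over to the relativistic kernel.

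\section{Formulation and Discussion}

From now on $0<\e\leq1$, and we drop the superscript $\e$ from $F,E,B,X$ and $H$. A fluid state is written $W=(w,E_W,B_W)$ and takes values in $\mathcal V=\nn\times\R^3\times\R^3$.

\subsection{Notation and Convention}

We write $|g|_\m$ for the norm of $L^2(\m\ud p)$, and $|g|_{1,\m}^2=|g|_\m^2+|\nabla_pg|_\m^2$ for that of $H^1(\m)$. The component of $g$ orthogonal to $\nn$ in $L^2(\m\ud p)$ is $g^\perp$. When $\m=\mu$, the inner product is $(\cdot,\cdot)$ and the projection onto $\nn$ is $\pk$. The inner product of $\mathcal X$ is $\br{\cdot,\cdot}$, and $\pk$ acts on the first component of $\mathcal X$. Greek indices run from $0$ to $3$, and $\partial_0=\dt$.

All Maxwellians \eqref{mw} have $w$ in a fixed compact convex neighborhood $\mathcal K\subset\{|b|<1-c\}$ of $0$. Constants may depend on $m$, $\bar n$ and $\mathcal K$. In particular, $e^{-Cp^0}\ls\m\ls e^{-p^0/C}$.

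\subsection{Weak Solutions}

Let $\en=h(F|\mu)+\frac12(|E|^2+|B|^2)$. Data $(F_0,E_0,B_0)$ are \emph{admissible} if $F_0\geq0$, the two divergence constraints in \eqref{max} hold, and
\begin{equation}\label{e0}
\ee_0:=\int_{\R^3}\en(0,x)\ud x<\infty.
\end{equation}
The stress-energy tensor is $T^{\alpha\nu}=\int p^\alpha p^\nu F\ud p/p^0+\Theta^{\alpha\nu}(E,B)$, where
\[
\Theta^{00}=\tfrac12(|E|^2+|B|^2),\quad\Theta^{0i}=\Theta^{i0}=(E\times B)_i,\quad\Theta^{ij}=\Theta^{00}\delta_{ij}-E_iE_j-B_iB_j.
\]
Define
\[
\sigma_F=\int\Phi F(q)\ud q,\qquad d_F=\int(\nabla_q\cdot\Phi)F(q)\ud q,\qquad\lambda_F=\nabla_p\cdot d_F,
\]
so that $\mathcal C[F,F]=\nabla_p\cdot(\sigma_F\nabla_pF+d_FF)$. A \emph{renormalization} is a concave $\beta\in C^2([0,\infty))$ with $\beta(0)=0$ which is constant near infinity. For smooth $F$,
\begin{equation}\label{ren}
\int\beta'(F)\,\mathcal C[F,F]\psi\ud p=Q_\beta(F;\psi)-\int\beta''(F)\,\sigma_F\nabla F\cdot\nabla F\,\psi\ud p,
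\end{equation}
where
\[
Q_\beta(F;\psi)=\int\Big\{\beta(F)\big[\nabla_p\cdot(\sigma_F\nabla_p\psi)-d_F\cdot\nabla_p\psi\big]+\big(F\beta'(F)-\beta(F)\big)\lambda_F\psi\Big\}\ud p.
\]
By Lemma \ref{ker}, $Q_\beta$ is defined for all $0\leq F\in L^1$ and $\psi\in C_c^2$.

\begin{definition}\label{weak}
A \emph{weak solution} with admissible data is a triple $(F,E,B)$ with $F\geq0$ and $\en\in L^\infty_tL^1_x$ which satisfies the following conditions. Equations hold in distributions, with initial values computed from the data.
\begin{enumerate}
\item[(W1)] The equations \eqref{max} and $\dt\rho+\nx\cdot j=0$ hold.
\item[(W2)] There are measures $R^{\alpha\nu}=R^{\alpha\nu}_t(\mathrm dx)\ud t$ and $G^\alpha$ on $[0,\infty)\times\R^3$, with $|R^{\alpha\nu}|\leq R^{00}$, $|(R^{i0})_i|\leq R^{00}$ and $|(G^i)_i|\leq G^0$, such that
\[
\partial_\nu(T^{\alpha\nu}+R^{\alpha\nu})=-\bar nE^\alpha-G^\alpha,\qquad E^0:=0.
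\]
\item[(W3)] Put $G_t=G^0([0,t)\times\R^3)$ and $\ee(t)=\ee_0-\frac1\e\int_0^t\!\int\dd(F)-G_t$. For a.e. $t$,
\[
\varsigma(t):=\ee(t)-\int\en(t,x)\ud x-R^{00}_t(\R^3)\geq0.
\]
\item[(W4)] For every renormalization $\beta$ and every $0\leq\psi\in C_c^\infty([0,\infty)\times\R^6)$,
\[
-\iiint\beta(F)\big\{\dt+\hp\cdot\nx-(E+\hp\times B)\cdot\nabla_p\big\}\psi-\iint\beta(F_0)\psi|_{t=0}\geq\frac1\e\iint Q_\beta(F;\psi).
\]
\end{enumerate}
\end{definition}

Smooth decaying solutions satisfy these conditions with $R=G=\varsigma=0$. Conversely, if $F$ is smooth, bounded and decays rapidly in $p$, then (W4) gives \eqref{vml} with ``$\geq$'', and conservation of mass forces equality.

\begin{proposition}\label{exist}
For every $\e$ and all admissible data, there exists a weak solution.
\end{proposition}

\subsection{Plasma Waves and Their Damping}\label{s-lin}

The linearized collision operator $\mathcal L$ has the Dirichlet form
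\[
\fa(g,\psi)=\frac12\iint\Phi\big(\nabla g(p)-\nabla g(q)\big)\cdot\big(\nabla\psi(p)-\nabla\psi(q)\big)\mu(p)\mu(q)\ud p\ud q.
\]
By Lemmas \ref{ker} and \ref{diss}, $\fa$ is bounded on $H^1(\mu)$ and coercive on $H^1(\mu)\cap\nn^\perp$. Hence $\mathcal L^{-1}:\nn^\perp\to H^1(\mu)\cap\nn^\perp$ is well defined. The collisionless part of the linearized system is the skew-symmetric operator
\[
\mathcal A(g,E,B)=\big(-\hp\cdot\nx g-\hp\cdot E,\ \nx\times B+(g,\hp),\ -\nx\times E\big).
\]
For a fluid state $W$, set
\[
AW=\pk\mathcal AW,\qquad\mathcal BW=(\hp\cdot\nx w+\hp\cdot E_W)^\perp,\qquad\Gamma=\mathcal B^*\mathcal L^{-1}\mathcal B.
\]
Then $\mathcal AW=AW-(\mathcal BW,0,0)$, and $\dt W=AW-\e\Gamma W$ is the linearized Chapman-Enskog (Navier-Stokes-Maxwell) system.

Write the Fourier symbol of $A$ as $\sum_\omega i\omega\Pi_\omega(k)$, where the $\Pi_\omega$ are its orthogonal eigenprojections. Define
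\[
\Pi=\sum_{\omega\neq0}\Pi_\omega,\qquad\gamma=\sum_{\omega\neq0}\Pi_\omega\Gamma\Pi_\omega,\qquad K=\sum_{\omega\neq\omega'}\frac{\Pi_\omega\Gamma\Pi_{\omega'}}{i(\omega-\omega')}.
\]
We extend $\Pi$ and $\gamma$ by zero to the orthogonal complement of $L^2(\R^3;\mathcal V)$ in $\mathcal X$. Note that $\gamma$ commutes with $A$.

A \emph{wave packet} is a real state $W_0=\Pi W_0$ with $\widehat W_0\in C_c^\infty(\R^3\setminus\{0\})$. Given a wave packet and a sign $\iota=\pm1$, put
\begin{equation}\label{W}
W(t)=(I+\iota\e K)\,e^{tA-\iota\e t\gamma}W_0,\qquad t\in J.
\end{equation}
Here $J=[0,\infty)$ if $\iota=1$, and $J=[0,\bar\tau/\e]$ with a fixed $\bar\tau$ if $\iota=-1$. By Lemma \ref{spec}, there is $s_0\geq1$, independent of $\e$, such that $w(t,x)\in\mathcal K$ for $t\geq s_0$.

\subsection{Key Propositions}

For a fluid state $W$, let $Z^{\alpha\nu}=\Theta^{\alpha\nu}(E-E_W,B-B_W)\ud x+R_t^{\alpha\nu}$ and
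\begin{equation}\label{HW}
\hh_W(t)=\int h(F|\mu e^w)\ud x+\int\big((1-c)Z^{00}-b_iZ^{i0}\big)+\varsigma(t).
\end{equation}
Since $1-c-|b|\gtrsim1$, the middle term is comparable to $Z^{00}(\R^3)$.

\begin{proposition}\label{key1}
Let $U$ be a regular solution. For a.e. $t<t_*$, the quantity $\hh_U(t)+G_t+\frac1\e\int_0^t\!\int\dd(F)$ is bounded by the R.H.S. of \eqref{rate}.
\end{proposition}

This contains Theorem \ref{local}. To state the long-time estimate, we write $\oo$ for any quantity which, for every $\eta>0$, satisfies
\[
|\oo|\leq\big(\eta+C_\eta(\e+s^{-1/2})\big)(1+\ee_0).
\]
The constant $C_\eta$ may depend on $W_0$ and $\bar\tau$, but not on $\e$, $s$, $t$ or the weak solution.

\begin{proposition}\label{key2}
Let $W$ be given by \eqref{W}, and let $s_0\leq s\leq t$ lie in $J$ outside a null set. If $\iota=1$, then
\begin{align}
\hh_W(t)&=\ee(t)-\br{X(t),W(t)}+\tfrac12\|W(t)\|^2+\oo,\label{k1}\\
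\hh_W(t)+G_t&\leq\hh_W(s)+G_s+\oo.\label{k2}
\end{align}
If $\iota=-1$, then
\begin{equation}\label{k3}
\br{X(t),W(t)}=\br{X(s),W(s)}+\oo.
\end{equation}
\end{proposition}

\subsection{Technical Overview}

The main difficulty in \cite{OWX} is that differentiating $\m$ produces a factor $p^0$. In the relative entropy identity this factor multiplies $F-\m$ linearly, and the entropy controls one moment. Together with a nonlinear coercivity estimate (Lemma \ref{diss}), this bounds the non-equilibrium flux by $\sqrt{\dd}+h$ at each $(t,x)$. The Lorentz force $\rho E+j\times B$ need not be integrable. We avoid it by using only the total stress-energy tensor.

This argument loses $\e t$, and the loss is real, because collisions damp the waves at times of order $1/\e$. To go further we must identify the viscous flux exactly. The kinetic equation is available only as the inequality (W4), whose defect we do not control. We therefore test it only with non-negative functions and subtract constants by using conservation of mass. The resulting cone of test functions is dense in $H^1(\mu)$. Approximating both the Chapman-Enskog corrector and its negative turns the inequality into an asymptotic identity (Lemma \ref{CE}).

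All nonlinear errors are bounded by the entropy density times the amplitude of the test wave, which decays like $t^{-3/2}$. Thus we never need a dispersive estimate for the kinetic solution itself.

Section 3 collects the preliminary lemmas. Sections 4 and 5 prove Propositions \ref{key1} and \ref{key2}. Section 6 proves Theorems \ref{main} and \ref{rad}, and Section 7 treats the r-LAN equation. Weak solutions are constructed in the appendix.

\section{Preliminaries}

Let $z=\hp-\hq$, and let $\pi_z$ be the orthogonal projection onto $z^\perp$.

\begin{lemma}\label{ker}
For $p\neq q$, we have $\Phi z=0$ and
\begin{equation}\label{phi}
(q^0)^{-2}\pi_z\ls\Phi\ls\min(p^0,q^0)^3\big(1+|p-q|^{-1}\big)\pi_z.
\end{equation}
For $|p|\leq r$, we have $|\nabla_p\cdot\Phi|+|\nabla_q\cdot\Phi|\leq C_r(1+|p-q|^{-2})$. Moreover,
\begin{equation}\label{lam}
\lambda_F(p)=\frac{8\pi m^2}{p^0}F(p)+\int\frac{4\kappa F(q)}{p^0q^0\sqrt{\kappa^2-1}}\ud q.
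\end{equation}
\end{lemma}

\begin{proof}
These are standard computations; compare \cite{Lem,SG,ST}. By scaling, take $m=1$. The matrix $S/(\kappa^2-1)$ is the spatial block of the projection onto the plane Minkowski-orthogonal to $p^\alpha$ and $q^\alpha$. This plane consists of the vectors $(\hq\cdot v,v)$ with $v\perp z$. Their squared length $|v|^2-(\hq\cdot v)^2$ lies between $|v|^2/(q^0)^2$ and $|v|^2$. Hence
\[
\pi_z\leq S/(\kappa^2-1)\leq(q^0)^2\pi_z.
\]
Also $1-|\hq|\leq\kappa/(p^0q^0)\leq2$, $\ \kappa^2-1\geq|p-q|^2/(p^0q^0)$ and $p^0\leq q^0+|p-q|$. These bounds and the symmetry in $p,q$ give \eqref{phi}.

Since $\nabla_p\kappa=q^0z$ and $\nabla_q\kappa=-p^0z$, functions of $\kappa$ commute with both divergences of $\Phi$. Differentiating $S/q^0$ gives
\[
\nabla_q\cdot\Phi=\frac{2\Lambda}{p^0q^0}(\kappa p-q),
\]
and symmetrically for $\nabla_p\cdot\Phi$. This proves the second assertion. If $\theta(\kappa)$ vanishes near $\kappa=1$, one more differentiation gives
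\begin{equation}\label{dd}
\nabla_p\cdot\nabla_q\cdot(\theta\Phi)=\frac{2(\theta\kappa^2)'}{p^0q^0\sqrt{\kappa^2-1}}.
\end{equation}
Since $\int f(\kappa)\ud q/q^0=4\pi\int_1^\infty f\sqrt{\kappa^2-1}\ud\kappa$, letting $\theta\uparrow1$ gives \eqref{lam}.
\end{proof}

In the next two lemmas, $F=F(p)\geq0$, $h=h(F|\m)<\infty$ and $g=2(\sqrt{F/\m}-1)$. Thus
\begin{equation}\label{Fg}
F-\m=\m\big(g+\tfrac14g^2\big).
\end{equation}

\begin{lemma}\label{ent}
For $w'\in\mathcal K$ and $\eta>0$, it holds that
\begin{gather}
|g|_\m^2\leq4h,\qquad\int p^0|F-\m|\ud p\ls\sqrt h+h,\qquad h(F|\mu e^{w'})\ls h+|w-w'|^2,\label{en1}\\
\int p^0g^2\m\ud p\leq\eta|g^\perp|_\m+C_\eta h.\label{en2}
\end{gather}
\end{lemma}

\begin{proof}
The first bound follows from $(\sqrt y-1)^2\leq y\log y-y+1$. For small $\theta>0$, Young's inequality gives
\[
\theta\int p^0|F-\m|\leq h+\int\m\big(e^{\theta p^0}-1-\theta p^0\big)\leq h+C\theta^2.
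\]
Optimizing in $\theta$ gives the second bound. The third then follows from
\[
h(F|\mu e^{w'})=h+\int(F-\m)(w-w')+h(\m|\mu e^{w'}).
\]

For \eqref{en2}, let $\Omega=\{F\leq C_0\sqrt\m\}$ with $C_0$ large. Off $\Omega$ we have $\log(F/\m)-1\gtrsim p^0$ and $\m g^2\leq4F$, so this region contributes $O(h)$. On $\Omega$ we have $\m g^2\ls\sqrt\m$, so $\int_\Omega(p^0)^2g^2\m\ls|g|_\m$ by the Cauchy-Schwarz inequality. Writing one factor $g$ as $(g-g^\perp)+g^\perp$, we obtain
\[
\int_\Omega p^0g^2\m\ls h+h^{1/4}|g^\perp|_\m.
\]
The last term is at most $\eta|g^\perp|_\m$ if $h\leq\eta^4$, and at most $2h/\eta$ otherwise.
\end{proof}

\begin{lemma}\label{diss}
There is $h_0>0$ such that $|g^\perp|_{1,\m}\ls\sqrt{\dd(F)}+h$ whenever $h\leq h_0$. Consequently, for all values of $h$,
\begin{equation}\label{micro}
|g^\perp|_\m\ls\sqrt{\dd(F)}+h.
\end{equation}
Moreover, $\fa(f,f)\gtrsim|f^\perp|_{1,\mu}^2$ for $f\in H^1(\mu)$.
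\end{lemma}

\begin{proof}
\textbf{Linear Estimate:} Let $B_1$ be the unit ball in $q$, and set
\[
\mathcal Rf=z\times\big(\nabla f(p)-\nabla f(q)\big),\qquad\mathcal Y=L^2\big(\m\ud p;H^{-1}(B_1)\big).
\]
The operator $\mathcal R$ vanishes on $\nn$. We claim that
\begin{equation}\label{lin}
|f^\perp|_{1,\m}\ls\|\mathcal Rf\|_{\mathcal Y}\qquad\text{for }f\in H^1(\m).
\end{equation}
Choose $\omega_k\in C_c^\infty(B_1)$, $k=1,2,3$, with $\int\omega_k=0$ and $\int\omega_k\hq=-e_k$. Then
\begin{equation}\label{test}
\int\omega_k\mathcal Rf\ud q=e_k\times\nabla f(p)+y_k[f](p),\qquad y_k[f]=\int f(q)\,z\times\nabla\omega_k(q)\ud q.
\end{equation}
The function $y_k[f]$ is affine in $\hp$ and bounded by $C\|f\|_{L^2(B_1)}$. Next,
\[
\int f^2\big(-\hp\cdot\nabla\log\m-\nabla\cdot\hp\big)\m=2\int f\,\hp\cdot\nabla f\,\m,
\]
and the bracket is bounded below by a positive constant for large $p$. These two identities give, for a fixed $r$,
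\[
|f|_{1,\m}\ls\|\mathcal Rf\|_{\mathcal Y}+\|f\|_{L^2(B_r)}.
\]
Suppose \eqref{lin} fails along a sequence $(\m_n,f_n)$ with $f_n=f_n^\perp$ and $|f_n|_{1,\m_n}=1$. By compactness of $\mathcal K$ and Rellich's theorem, we obtain a limit $(\m,f)$ with $f=f^\perp\neq0$ and $\mathcal Rf=0$ on $\R^3\times B_1$. By \eqref{test}, $\nabla f=b'+L\hp$ for a vector $b'$ and a matrix $L$. Then $z\times Lz=0$ on an open set, so $L$ is a multiple of the identity. Hence $f\in\nn$, a contradiction. This proves \eqref{lin}. By \eqref{phi}, it also proves the coercivity of $\fa$.

\textbf{Nonlinear Estimate:} Assume $\dd=\dd(F)<\infty$. Let $u=1+g/2$ and
\[
\Xi=z\times(\nabla_p-\nabla_q)\big(u(p)u(q)\big).
\]
The operator $z\times(\nabla_p-\nabla_q)$ annihilates $\m(p)\m(q)$. So \eqref{phi} shows that, off the diagonal, $\Xi$ has norm $\ls\sqrt\dd$ in $L^2(\m\ud p;L^2(B_1))$. No distribution is supported on the diagonal. Indeed, $|z|\ls|p-q|$, so the operator maps cutoffs of shrinking neighborhoods of the diagonal to uniformly bounded functions with shrinking supports.

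Testing with $\omega_k$ gives
\[
2\int\omega_k\Xi\ud q=v_k\times\nabla g+u\,y_k[g],\qquad v_k(p)=\int z\,u(q)\,\omega_k\ud q=e_k+O(|g|_\m).
\]
If $h_0$ is small, the map $\xi\mapsto(v_k\times\xi)_k$ has a smooth bounded left inverse. Hence $g\in H^1(\m)$ and $|g|_{1,\m}\ls\sqrt\dd+|g|_\m$. Finally,
\[
\mathcal Rg=2\Xi-\tfrac12z\times\big(g(q)\nabla g(p)-g(p)\nabla g(q)\big),
\]
so $\|\mathcal Rg\|_{\mathcal Y}\ls\sqrt\dd+|g|_\m|g|_{1,\m}\ls\sqrt\dd+h$. Now apply \eqref{lin}. For $h>h_0$, \eqref{micro} follows from \eqref{en1}.
\end{proof}

\begin{lemma}\label{spec}
The symbols of $\Pi$, $\gamma$ and $K$ are smooth for $k\neq0$, and $\gamma(k)$ is positive definite on the range of $\Pi(k)$. The function \eqref{W} solves
\begin{equation}\label{Weq}
\dt W=AW-\iota\e\Gamma W+\e^2V,\qquad V=(\Gamma K-K\gamma)e^{tA-\iota\e t\gamma}W_0.
\end{equation}
On $J$, the function $\sw=|V|+\sum_{l\leq2}|\nabla_{t,x}^lW|$ satisfies
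\begin{equation}\label{decay}
\|\sw(t)\|_{L^2}\leq Ce^{-\e t/C},\qquad\|\sw(t)\|_{L^\infty}\leq C(1+t)^{-3/2},
\end{equation}
where $C$ depends on $W_0$ and $\bar\tau$.
\end{lemma}

\begin{proof}
Let $\bar m=(p_1,p_1)$ and $\varpi=\pk\big(|p|^2/3p^0\big)$. With $w_0=a+cp^0$, the equation $\dt W=AW$ reads
\begin{gather*}
\dt w_0=-\varpi\,\nx\cdot b,\qquad\bar m\,\dt b=-\nx(w_0,\varpi)-\bar nE_W,\\
\dt E_W=\nx\times B_W+\bar nb,\qquad\dt B_W=-\nx\times E_W.
\end{gather*}
Splitting into longitudinal and transverse parts, we find the frequencies $0,\pm\omega_\parallel,\pm\omega_\perp$, where
\[
\omega_\parallel^2=\frac{\bar n^2}{\bar m}+\frac{|\varpi|_\mu^2}{\bar m}|k|^2,\qquad\omega_\perp^2=\frac{\bar n^2}{\bar m}+|k|^2.
\]
Since $0<|\varpi|_\mu^2<\bar m/3$, they are distinct for $k\neq0$. So the symbols are smooth there.

Suppose $\gamma(k)$ has a null vector in the range of $\Pi_\omega(k)$, with $\omega\neq0$. Then $\mathcal B(k)$ annihilates this vector, so it is an eigenvector of $\mathcal A(k)$:
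\[
i(\omega+\hp\cdot k)w+\hp\cdot E_W=0.
\]
The part even in $p$ gives $\omega(a+cp^0)p^0+(k\cdot p)(b\cdot p)=0$. As $p^0$ is not a polynomial, $a=0$. Taking $p=0$ gives $c=0$, and then $b=0$. Hence $E_W=0$, and $\omega B_W=-k\times E_W=0$. This proves positivity.

Equation \eqref{Weq} follows from $AK-KA=\Gamma-\gamma-\Pi_0\Gamma\Pi_0$ and $\Pi_0W_0=0$. For $t\in J$, each $k$-derivative of $e^{-\iota\e t\gamma}\widehat W_0$ is $O(e^{-\e t/C})$. The Hessians of $\omega_\parallel$ and $\omega_\perp$ are non-degenerate. So \eqref{decay} follows from Plancherel's theorem and stationary phase.
\end{proof}

For a regular solution $U$, put
\[
\phi=\big\{\dt+\hp\cdot\nx-(E_U+\hp\times B_U)\cdot\nabla_p\big\}\log\m.
\]
Equation \eqref{em} says that $\phi\perp\nn$ in $L^2(\m\ud p)$. This determines $\dt w$, and therefore
\begin{equation}\label{phib}
|\dt U|+|\phi|/p^0\ls|U|+|\nx U|.
\end{equation}

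\begin{lemma}\label{scat}
A global regular solution with $\int_0^\infty\|U\|_{W^{1,\infty}}\ud t<\infty$ scatters, and $U_+\neq0$ unless $U=0$.
\end{lemma}

\begin{proof}
For $\varphi\in\nn$ we have $(\phi,\varphi)=\int\phi\varphi(\mu-\m)\ud p$. Hence $|\dt U-AU|\ls|U|(|U|+|\nx U|)$. By Gronwall's inequality, $\|U(t)\|$ stays comparable to $\|U(0)\|$, and $e^{-tA}U(t)$ has a limit $U_+$ of comparable norm. Along a sequence $t_n\to\infty$ we have $\|U(t_n)\|_{L^\infty}\to0$, so $U(t_n)\rightharpoonup0$. Since $\Pi_0U(t_n)\to\Pi_0U_+$, we get $\Pi_0U_+=0$.
\end{proof}

\section{Relative Entropy Estimates}\label{s-rel}

By \eqref{en1}, the deviations from equilibrium of all densities and fluxes in (W1)--(W2) are sums of finite measures and $L^2_x$ functions, uniformly in time. A cutoff argument therefore allows $C^1$ test functions which lie in $L^2_x\cap L^\infty_x$ together with their first derivatives, between almost any two times.

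\begin{proof}[Proof of Proposition \ref{key1}]
A tilde denotes the difference between the weak solution and the fluid solution. Write $w=a+\ell_\alpha p^\alpha$ with $\ell=(c,b)$. Taking $\varphi=w$ in \eqref{em} and adding the field energy shows that
\[
\ee_U=\int\Big(h(\m|\mu)+\Theta^{00}(E_U,B_U)\Big)\ud x
\]
is constant. Since $h(F|\m)=h(F|\mu)-h(\m|\mu)-\int(F-\m)w\ud p$, we have
\begin{equation}\label{split}
\hh_U=\ee-\ee_U-\int\big(a\tilde\rho+\ell_\alpha\mathsf T^{\alpha0}+\tilde E\cdot E_U+\tilde B\cdot B_U\big),
\end{equation}
where $\mathsf T^{\alpha\nu}=\int p^\alpha p^\nu(F-\m)\ud p/p^0+Z^{\alpha\nu}$.

\textbf{Balance Laws for the Difference:} Let $f^\alpha(\rho,j;E,B)=(j\cdot E,\ \rho E+j\times B)$. Smooth solutions of \eqref{max} satisfy $\partial_\nu\Theta^{\alpha\nu}=f^\alpha(\rho-\bar n,j;E,B)$. The polarized form of this identity remains valid when one of the two fields is $C^1$. Apply it to the bilinear expression $\Theta(E,B)-\Theta(E_U,B_U)-\Theta(\tilde E,\tilde B)$, and subtract the fluid balance law from (W2). This gives
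\begin{equation}\label{diff}
\partial_\nu\mathsf T^{\alpha\nu}=-G^\alpha-\mathsf f^\alpha,\qquad\mathsf f^\alpha=f^\alpha(\rho_U,j_U;\tilde E,\tilde B)+f^\alpha(\tilde\rho,\tilde j;E_U,B_U).
\end{equation}
By \eqref{max}, we also have $\frac{\mathrm d}{\mathrm dt}\int(\tilde E\cdot E_U+\tilde B\cdot B_U)=\int\mathsf f^0$.

\textbf{Force Terms:} Since $\nabla_p\log\m=b+(c-1)\hp$,
\[
\ell_\alpha\mathsf f^\alpha-\mathsf f^0=\int\Big(\m(\tilde E+\hp\times\tilde B)+(F-\m)(E_U+\hp\times B_U)\Big)\cdot\nabla_p\log\m\ud p.
\]
The first part integrates to zero. Now test the continuity equation with $a$ and \eqref{diff} with $\ell_\alpha$, and insert the results in \eqref{split}. We obtain
\begin{equation}\label{id}
\begin{aligned}
&\hh_U(t)+\frac1\e\int_0^t\!\!\int\dd(F)+\int_{[0,t)\times\R^3}\big((1-c)G^0-b_iG^i\big)\\
&\qquad=\hh_U(0)-\int_0^t\!\!\int\partial_\nu\ell_\alpha\,Z^{\alpha\nu}-\int_0^t\!\!\iint(F-\m)\phi.
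\end{aligned}
\end{equation}
The last term on the L.H.S. is $\gtrsim G_t$.

\textbf{First Two Terms on the R.H.S. of \eqref{id}:} We have $\hh_U(0)\ls H(0)$. Since $|Z^{\alpha\nu}|\leq Z^{00}$, the second term is bounded by $C\int_0^t\|U\|_{W^{1,\infty}}\hh_U$.

\textbf{Last Term on the R.H.S. of \eqref{id}:} Let $g$ and $h$ be taken relative to $\m$. Using $\phi\perp\nn$, together with \eqref{Fg}, \eqref{phib}, \eqref{en2} and \eqref{micro},
\begin{align*}
\Big|\int(F-\m)\phi\ud p\Big|&\ls\big(|U|+|\nx U|\big)\Big(|g^\perp|_\m+\int p^0g^2\m\Big)\ls\big(|U|+|\nx U|\big)\big(\sqrt\dd+h\big).
\end{align*}
Its integral in $x$ is at most $\frac1{2\e}\int\dd+C\e\|U\|_{H^1}^2+C\|U\|_{W^{1,\infty}}\hh_U$.

\textbf{Summary:} We absorb the dissipation and apply Gronwall's inequality.
\end{proof}

\section{Macroscopic Estimates and Wave Damping}

In this section, $g$, $g^\perp$ and $h$ are taken relative to $\mu$, so that $X=(g,E,B)$. Let $\sg=g^\perp$ where $h\leq h_0$, and $\sg=0$ elsewhere. By Lemma \ref{diss},
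\begin{equation}\label{sg}
|\sg|_{1,\mu}+|g^\perp|_\mu\ls\sqrt\dd+h,\qquad|g^\perp-\sg|_\mu\ls h.
\end{equation}
Let $W$ be given by \eqref{W}. Constants may now depend on $W_0$ and $\bar\tau$. By \eqref{decay} and (W3),
\begin{equation}\label{err}
\int_s^t\!\!\int\sw\big(\sqrt\dd+\e\sqrt\en\big)\ls\sqrt{\ee_0},\qquad\int_s^t\!\!\int\sw\,\en\ls s^{-1/2}\ee_0.
\end{equation}
Thus, if an integrand is bounded by $\sw\big(\eta(\sqrt\dd+\e\sqrt\en)+C_\eta\en\big)$ for every $\eta>0$, then its integral is $\oo$.

The Chapman-Enskog corrector is the finite sum
\[
\Psi=\mathcal L^{-1}\mathcal BW=\sum_iY_i(t,x)\Psi_i(p),
\]
where the $Y_i$ are the components of $(\nx w,E_W)$ and the $\Psi_i\in H^1(\mu)\cap\nn^\perp$ are fixed.

\subsection{Dissipation Estimate}

We first need a lower bound for $\dd$ with the sharp constant.

\begin{lemma}\label{sharp}
It holds that
\[
\int_s^t\!\!\int\Big(\frac1\e\dd+2\fa(\sg,\Psi)+\e\,\fa(\Psi,\Psi)\Big)\geq\oo.
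\]
\end{lemma}

\begin{proof}
A star denotes evaluation at $q$. Put $\widetilde\nabla=\nabla_p-\nabla_q$ and $\|v\|_\Phi^2=\frac12\iint\Phi v\cdot v\,\mu\mu_*$. Let $\psi\in\operatorname{span}\{\Psi_i\}$ with $\fa(\psi,\psi)=1$. Choose $v\in C_c^\infty(\{p\neq q\})$ with $\|v-(\nabla\psi-\nabla\psi_*)\|_\Phi\leq\eta$. By compactness, finitely many $v$ suffice for all such $\psi$.

Where $h\leq h_0$, expand $\sqrt{FF_*}=\sqrt{\mu\mu_*}(1+g/2)(1+g_*/2)$ and use $\Phi\widetilde\nabla(\mu\mu_*)=0$. This gives
\[
\iint\sqrt{\mu\mu_*}\,\Phi v\cdot\widetilde\nabla\sqrt{FF_*}=\frac12\iint\mu\mu_*\Phi v\cdot(\nabla\sg-\nabla\sg_*)-\frac14\iint gg_*\,\widetilde\nabla\cdot(\mu\mu_*\Phi v).
\]
The L.H.S. is bounded by $\|v\|_\Phi\sqrt\dd$. The R.H.S. equals $\fa(\sg,\psi)+O(\eta|\sg|_{1,\mu})+O(C_\eta h)$. By \eqref{sg} and homogeneity,
\[
|\fa(\sg,\Psi)|\leq\big((1+C\eta)\sqrt\dd+C_\eta h\big)\,\fa(\Psi,\Psi)^{1/2}.
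\]
This is trivially true where $h>h_0$. Completing the square, the integrand in the lemma is at least $-C\sw(\eta\sqrt\dd+C_\eta h)$. We conclude by \eqref{err}.
\end{proof}

\subsection{Identification of the Viscous Flux}

For a function $\psi(t,x,p)$, define the linear functional
\[
\mathcal T[\psi]=\int_s^t\!\!\int\Big\{\fa(\sg,\psi)-\e\big(g,(\dt+\hp\cdot\nx)\psi\big)+\e(\hp\cdot E,\psi)\Big\}.
\]

\begin{lemma}\label{one}
Let $\psi=\chi-c_0$, where $0\leq\chi\in C_c^\infty(\R^3_p)$ and $c_0\in\R$. Let $\zeta(t,x)\geq0$ be Lipschitz with $\zeta+|\nabla_{t,x}\zeta|\ls\sw$. Then
\[
\mathcal T[\zeta\psi]\geq-C_\psi(\e+s^{-1/2})(1+\ee_0).
\]
\end{lemma}

\begin{proof}
Constants here depend on $\psi$. Fix a renormalization with $\beta(y)=y$ for $y\leq4\max\mu$, and a ball $B_r$ containing the support of $\chi$. Where $F>4\max\mu$, we have $g\geq2$ and $F\leq\mu g^2$. Hence, on $B_r$,
\begin{equation}\label{beta}
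|\beta(F)-\mu|\ls\min(1,|g|),\quad|\beta(F)-\mu-\mu g|\ls g^2,\quad|F\beta'(F)-\beta(F)|\ls\min(1,g^2).
\end{equation}

\textbf{Collision Term:} Let
\[
\mathcal I(u,v)=\int u\big[\nabla\cdot(\sigma_v\nabla\chi)-d_v\cdot\nabla\chi\big]\ud p.
\]
By Lemma \ref{ker}, the kernel of this form is bounded by $C\mathbf 1_{|p|\leq r}(1+|p-q|^{-2})$. Therefore
\[
|\mathcal I(u,\mu)|\ls\|u\|_{L^1(B_r)},\quad|\mathcal I(u,\mu g)|\ls\|u\|_{L^2(B_r)}|g|_\mu,\quad|\mathcal I(u,\mu g^2)|\ls\|u\|_{L^\infty(B_r)}|g|_\mu^2.
\]
By \eqref{lam}, the form $\int u\lambda_v\chi$ obeys the same three bounds. Split $F=\mu+\mu g+\frac14\mu g^2$ in the second argument, and use \eqref{beta} and $\mathcal I(\mu,\mu)=0$. We get
\[
Q_\beta(F;\chi)=\mathcal I(\mu g,\mu)+\mathcal I(\mu,\mu g)+O(h).
\]
Where $h\leq h_0$, we have $g\in H^1(\mu)$, and the linear terms equal $-\fa(g,\chi)=-\fa(\sg,\psi)$. Elsewhere they are $O(\sqrt h)=O(h)$. Thus $Q_\beta(F;\chi)=-\fa(\sg,\psi)+O(h)$.

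\textbf{Transport Terms:} Subtract $c_0$ times the continuity equation from (W4). In distributions,
\begin{equation}\label{mom}
\e\Big(\partial_\nu M^\nu+\int\beta(F)(E+\hp\times B)\cdot\nabla\chi\ud p\Big)\geq-\fa(\sg,\psi)-Ch,
\end{equation}
where, by \eqref{Fg} and \eqref{beta},
\[
M^\nu=\int\frac{p^\nu}{p^0}\Big((\beta(F)-\mu)\chi-c_0(F-\mu)\Big)\ud p=\Big(g,\frac{p^\nu}{p^0}\psi\Big)+O(h).
\]
By \eqref{beta} and integration by parts, the force integral in \eqref{mom} equals $(\hp\cdot E,\psi)+O(\en)$.

\textbf{Summary:} Test \eqref{mom} with $\zeta$ on $[s,t]$. The boundary terms are $O(\e(1+\ee_0))$. The other errors are bounded by $C\int_s^t\!\int\sw\,\en$, and \eqref{err} finishes the proof.
\end{proof}

\begin{lemma}\label{CE}
It holds that
\[
\int_s^t\!\!\int\fa(\sg,\Psi)+\e\int_s^t\br{X,\Gamma W}=\oo.
\]
\end{lemma}

\begin{proof}
The functions $\psi$ allowed in Lemma \ref{one} are dense in $H^1(\mu)$. Indeed, let $f\in C_c^\infty$ and $c_0=\max|f|$, and let $\chi_r\geq0$ be a standard cutoff equal to $1$ on $B_r$. For large $r$, the function $(f+c_0\chi_r)-c_0$ is allowed, and it tends to $f$ in $H^1(\mu)$.

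Choose allowed functions $\psi_i^\pm$ with $|\psi_i^\pm\mp\Psi_i|_{1,\mu}\leq\eta$, and set
\[
\Psi'=\sum_i\big(\max(Y_i,0)\,\psi_i^++\max(-Y_i,0)\,\psi_i^-\big).
\]
Then $|\Psi'-\Psi|_{1,\mu}+|\nabla_{t,x}(\Psi'-\Psi)|_\mu\ls\eta\sw$. By \eqref{sg} and \eqref{err}, $|\mathcal T[\Psi'-\Psi]|\ls\eta(1+\ee_0)$. Applying Lemma \ref{one} to each term of $\Psi'$ gives $\mathcal T[\Psi]\geq\oo$. The same argument applies to $-\Psi$. Hence $\mathcal T[\Psi]=\oo$.

By the definition of $\mathcal A$,
\[
\mathcal T[\Psi]=\int_s^t\!\!\int\big\{\fa(\sg,\Psi)-\e(g^\perp,\dt\Psi)\big\}+\e\int_s^t\br{X,\mathcal A(\Psi,0,0)}.
\]
Skew-symmetry gives $\pk\mathcal A(\Psi,0,0)=\mathcal B^*\Psi=\Gamma W$. The rest of $\mathcal A(\Psi,0,0)$ pairs only with $g^\perp$. The terms containing $g^\perp$ are bounded by $C\e\int_s^t\!\int\sw(\sqrt\dd+h)$, which is $\oo$.
\end{proof}

\subsection{Local Conservation Laws}

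\begin{lemma}\label{mac}
It holds that
\[
\br{X,W}\Big|_s^t=\int_s^t\!\!\int\fa(\sg,\Psi)-\iota\e\int_s^t\br{X,\Gamma W}+\oo.
\]
\end{lemma}

\begin{proof}
Let $X'=(F/\mu-1,E,B)=X+(g^2/4,0,0)$. Test the continuity equation with $a$, (W2) with $(c,b)$, and the two evolution equations in \eqref{max} with $(E_W,B_W)$. By \eqref{decay} and (W3), all terms containing $\Theta$, $R$ or $G$ are $O(s^{-1/2}\ee_0)$. The ion force contributes $-\bar nb\cdot E=-(w,\hp)\cdot E$. Adding the results,
\[
\br{X',W}\Big|_s^t=\int_s^t\br{X',\dt W-\mathcal AW}+\oo.
\]
By \eqref{Weq}, $\dt W-\mathcal AW=(\mathcal BW,0,0)-\iota\e\Gamma W+\e^2V$. The term with $V$ is $\oo$ by \eqref{en1} and \eqref{err}. By \eqref{en2} and \eqref{sg},
\[
\int p^0g^2\mu\ud p\leq\eta\min\big(\sqrt\dd,\sqrt h\big)+C_\eta h.
\]
So replacing $X'$ by $X$ in the remaining terms, including the boundary terms, costs $\oo$. Finally, $(g,\mathcal BW)=\fa(\sg,\Psi)+O(\sw h)$ by \eqref{sg}.
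\end{proof}

\begin{proof}[Proof of Proposition \ref{key2}]
If $\iota=-1$, Lemmas \ref{CE} and \ref{mac} give \eqref{k3}. Let $\iota=1$. Expanding \eqref{HW},
\[
\hh_W=\ee-\br{X',W}+\iint\mu(e^w-1-w)+\int\Theta^{00}(E_W,B_W)-\int\big(cZ^{00}+b_iZ^{i0}\big).
\]
Since $\|W(t)\|_{L^\infty}\ls s^{-3/2}$ and $\br{X'-X,W}=\oo$, this gives \eqref{k1}. By Lemmas \ref{CE} and \ref{mac}, and by \eqref{Weq},
\[
\br{X,W}\Big|_s^t=2\int_s^t\!\!\int\fa(\sg,\Psi)+\oo,\qquad\frac12\|W\|^2\Big|_s^t=-\e\int_s^t\!\!\int\fa(\Psi,\Psi)+O(\e).
\]
Inserting these in \eqref{k1}, we obtain
\[
\hh_W(t)+G_t-\hh_W(s)-G_s=-\int_s^t\!\!\int\Big(\frac1\e\dd+2\fa(\sg,\Psi)+\e\,\fa(\Psi,\Psi)\Big)+\oo.
\]
Lemma \ref{sharp} now gives \eqref{k2}.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{rad}}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a small $\eta>0$. The implicit constants below do not depend on $\eta$. By \eqref{en1}, $\ee_0\ls1+H(0)$. Choose a wave packet with $\|W_0-U_+\|\leq\eta$, and define $W$ by \eqref{W} with $\iota=1$. Take $T$ large and then $\e$ small, so that the terms $\oo$ in Proposition \ref{key2} are at most $\eta^2(1+\ee_0)$ for $s\geq T$, and so that for $t\geq T$
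\begin{equation}\label{choice}
\|U(t)-e^{tA}U_+\|+\|e^{tA}W_0\|_{L^\infty}+\|W(t)\|_{L^\infty}+\|W(t)-e^{tA-\e t\gamma}W_0\|\leq\eta.
\end{equation}

\textbf{Times up to $T+1$:} For small $\e$, Proposition \ref{key1} gives
\begin{equation}\label{short}
\hh_U(t)+G_t+\frac1\e\int_0^t\!\!\int\dd\leq C_TH(0)+\eta^2\leq2\eta^2\qquad\text{for a.e. }t\leq T+1.
\end{equation}
By \eqref{en1}, $\|X-X_U\|^2\ls\hh_U$. The set $\{U_+\}\cup X_U([0,T+1])$ is compact in $\mathcal X$. So, for small $\e$ and $t\leq T+1$, the operator $e^{-\e t\gamma}$ moves its points by at most $\eta$. Hence the quantities in \eqref{m1}--\eqref{m3} are $O(\eta)$ on $[0,T+1]$.

\textbf{Later Times:} Pick $s\in[T,T+1]$ outside the exceptional null sets. Then $\|W(s)-U(s)\|\ls\eta$, so \eqref{en1} gives $\hh_W(s)\ls\hh_U(s)+\eta^2$. By \eqref{k2} and \eqref{short},
\begin{equation}\label{long}
\hh_W(t)+G_t\ls\eta^2\qquad\text{for $t=s$ and a.e. }t\geq s.
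\end{equation}
In particular $\|X-X_W\|\ls\eta$. The map $W\mapsto X_W$ is Lipschitz in $L^2$, and $\|X_W-W\|\ls\|W\|_{L^\infty}\|W\|$. We apply these facts to $W(t)$ and to $e^{tA}W_0$. By \eqref{choice},
\begin{equation}\label{two}
X(t)=e^{tA-\e t\gamma}U_++O(\eta),\qquad X_U(t)=e^{tA}U_++O(\eta)\qquad\text{in }\mathcal X.
\end{equation}
Since $\eta$ is arbitrary, this proves \eqref{m2}.

By \eqref{choice}, $U(t)-W(t)$ is $O(\eta)$ in $L^2$ of every unit ball. With \eqref{en1} and \eqref{long}, this proves \eqref{m1}.

\textbf{Entropy Production:} By \eqref{k1}, \eqref{long} and \eqref{two},
\[
\ee(t)=\tfrac12\|e^{-\e t\gamma}U_+\|^2+O(\eta)\qquad\text{for $t=s$ and a.e. }t\geq s.
\]
Taking $t=s$ and using \eqref{short} gives $\ee_0=\frac12\|U_+\|^2+O(\eta)$. Since $\frac1\e\int_0^t\!\int\dd=\ee_0-\ee(t)-G_t$, we obtain \eqref{m3}.

\textbf{Sharp Time Scale:} By \eqref{short} and \eqref{two}, uniformly for a.e. $t\geq0$,
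\[
\|X(t)-X_U(t)\|=\|(I-e^{-\e t\gamma})U_+\|+O(\eta).
\]
The function $\tau\mapsto\|(I-e^{-\tau\gamma})U_+\|$ is continuous and non-decreasing, and it vanishes at $0$. If $U_+\neq0$, it is positive for $\tau>0$ by Lemma \ref{spec}. This proves the last assertion.
\end{proof}

\begin{remark}
For the solutions of Theorem \ref{gip}, the constant $C_T$ in \eqref{short} does not depend on $T$. Keeping $H^\e(0)$ in the proof then bounds the quantity in \eqref{m1}, and the square of the one in \eqref{m2}, by $CH^\e(0)+\omega(\e)$. Here $C$ and $\omega(\e)\to0$ depend only on $U$. This is a stability estimate for perturbations of any size, uniform in $t$ and in small $\e$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{rad}]
Take a countable set of wave packets which, for every $l\in\mathbb N$, contains an $L^2$-dense subset of the packets with spectrum in $\{1/l<|k|<l\}$. Let $N_\e$ be the union of the exceptional sets in (W3) and in Proposition \ref{key2}, for these packets and all $\bar\tau\in\mathbb N$. Off $N_\e$ we have $\|X(t)\|^2\leq4\ee_0$. Pick $s_\e\in[\e^{-1/2},2\e^{-1/2}]\setminus N_\e$, and pass to a subsequence along which $e^{-s_\e A}\Pi X(s_\e)$ has a weak limit $U_+$.

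Let $t_\e$ be as in the theorem, and let $Y$ be a weak limit point of $e^{-t_\e A}\Pi X(t_\e)$. For $\iota=-1$ and $\bar\tau>\tau$,
\[
\br{X(t),W(t)}=\br{e^{-tA}\Pi X(t),e^{\e t\gamma}W_0}+O(\e).
\]
Apply \eqref{k3} between the times $s_\e$ and $t_\e$, both of which tend to infinity. This gives $\br{Y,e^{\tau\gamma}W_0}=\br{U_+,W_0}$. By density, $Y=e^{-\tau\gamma}U_+$.
\end{proof}

\section{Relativistic Landau Equation}

\begin{proof}[Proof of Theorem \ref{lan}]
Weak solutions are defined by setting $E=B=0$ in Definition \ref{weak} and dropping \eqref{max}. Lemmas \ref{ker}--\ref{diss} do not involve the fields. In Section \ref{s-rel} we now have $Z=R$, and \eqref{diff} holds with $\mathsf f=0$ directly by (W2). So \eqref{id} and the estimates after it are unchanged. The construction in the appendix also applies, with the field equations omitted.
\end{proof}

\appendix
\section{Construction of Weak Solutions}

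We prove Proposition \ref{exist} for fixed $\e$. We use the following form of velocity averaging \cite{LPT,PS}. Let $1<l\leq2$ and $N\geq0$. Suppose that $u_n$ is bounded in $L^l(\R^7)$, with supports in a fixed compact set, and that
\begin{equation}\label{avg}
(\dt+\hp\cdot\nx)u_n=(1-\Delta_{t,x})^{1/2}(1-\Delta_p)^{N/2}v_n
\end{equation}
with $v_n$ relatively compact in $L^l$. Then $\int u_n\psi\ud p$ is relatively compact in $L^l$ for each $\psi\in C_c^\infty$.

\textbf{Approximate Data:} Mollify $(F_0,E_0,B_0)$ in $x$ at scale $\delta$. Take a finite smooth partition of unity $\{\theta_i(p)\}$ in which one function is supported in $\{|p|\geq1/\delta\}$ and equals $1$ for $|p|\geq1+1/\delta$, and the others have supports of diameter at most $\delta$. Apply the map
\[
F\mapsto\mu\sum_i\theta_i\frac{\int\theta_iF}{\int\theta_i\mu}.
\]
This map preserves $\rho$, is uniformly bounded on $L^1(p^0\ud p)$, and tends strongly to the identity there. Finally, take the convex combination with $(\mu,0,0)$, giving the latter weight $\delta$.

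Each step preserves the constraints and, by Jensen's inequality, does not increase $\ee_0$. The new data $F_0^\delta/\mu\geq\delta$, $E_0^\delta$ and $B_0^\delta$ are bounded with all their derivatives. As $\delta\to0$, the fields converge in $L^2$, and $F^\delta_0\to F_0$ in $L^1_{\rm loc}(\mathrm dx;L^1(p^0\ud p))$.

\textbf{Regularized System:} Let $\Phi_\delta=\theta\big((\kappa-1)/\delta\big)\chi(\delta p)\chi(\delta q)\Phi$. Here $\theta$ increases smoothly from $0$ to $1$ on $[1,2]$, and $\chi$ is a radially non-increasing cutoff equal to $1$ near $0$. Then $\Phi_\delta\in C_c^\infty$ and $\Phi_\delta\uparrow\Phi$. By Lemma \ref{ker} and \eqref{dd}, the maps
\begin{equation}\label{coef}
F\mapsto\sigma^\delta_F,\ \nabla_p\cdot\sigma^\delta_F,\ d^\delta_F,\ \lambda^\delta_F
\end{equation}
are uniformly bounded from $L^1(\R^3)$ to $L^1(B_r)$ for small $\delta$, and they converge strongly to the unregularized maps. We solve
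\begin{gather*}
\dt F+\hp\cdot\nx F-(E+\hp\times B)\cdot\nabla_pF=\tfrac1\e\mathcal C_\delta[F,F]+\delta\Delta_xF+\delta\nabla_p\cdot(\nabla_pF+\hp F),\\
\dt E-\nx\times B=j+\delta\Delta E,\qquad\dt B+\nx\times E=\delta\Delta B.
\end{gather*}
The equation for $F/\mu$ is uniformly parabolic on $\R^6$. Its coefficients are affine, with smooth bounded weights, in $E$, $B$ and integrals of $F$ against $C_c^\infty$ kernels. Schauder estimates \cite{LSU} and a contraction argument give a positive local solution for which $F/\mu$, $E$ and $B$ are bounded with all their derivatives.

To continue it, note that $\dt\rho-\delta\Delta\rho=-\nx\cdot j$ with $|j|\leq\rho$. Duhamel's formula bounds $\rho$ on finite time intervals, and then bounds $E$ and $B$ in a H\"older norm. The coefficients are now bounded, so the maximum principle bounds $F/\mu$ above and below. The De Giorgi-Nash and Schauder estimates \cite{LSU} then bound all derivatives. Hence the solution $(F^\delta,E^\delta,B^\delta)$ is global. The constraints persist, because $\nx\cdot E+\rho-\bar n$ and $\nx\cdot B$ solve the heat equation.

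\textbf{Uniform Bounds:} Let
\[
G_\delta^0=\delta\big(|\nabla E^\delta|^2+|\nabla B^\delta|^2\big),\qquad(G^i_\delta)_i=2\delta\sum_k\partial_kE^\delta\times\partial_kB^\delta,
\]
so that $|(G^i_\delta)_i|\leq G^0_\delta$. Direct computation gives
\begin{gather}
\partial_\nu T_\delta^{\alpha\nu}=-\bar n(E^\delta)^\alpha-G_\delta^\alpha+\delta\Delta T_\delta^{\alpha0}+O(\delta\rho^\delta),\label{aT}\\
\dt\en_\delta+\nx\cdot\mathsf q_\delta-\delta\Delta\en_\delta+\frac1\e\dd_\delta(F^\delta)+G^0_\delta+\delta\int F^\delta\Big|\nabla_{x,p}\log\frac{F^\delta}\mu\Big|^2\ud p=0,\label{aH}
\end{gather}
where the flux satisfies $|\mathsf q_\delta|\leq\en_\delta$. Integrate \eqref{aH} against $e^{-\eta\sqrt{1+|x|^2}}$ and let $\eta\to0$. This shows that $\int\en_\delta(t)$, plus the integral of the last three terms over $[0,t]\times\R^3$, is at most $\ee_0$.

Along a subsequence, the fields therefore converge weakly-$*$ in $L^\infty_tL^2_x$. Also $F^\delta$ is equi-integrable, and $F^\delta\rightharpoonup F$ in $L^1(\mathcal Q\times\R^3)$ for every bounded set $\mathcal Q$ of $(t,x)$.

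\textbf{Strong Compactness:} Multiply the kinetic equation by $\beta'(F^\delta)$. By \eqref{ren} and \eqref{coef},
\begin{equation}\label{ab}
(\dt+\hp\cdot\nx)\beta(F^\delta)=\nx\cdot\big(\delta\nx\beta(F^\delta)\big)+\sum_{|\alpha|\leq2}\partial_p^\alpha k_\alpha^\delta+\nu^\delta,
\end{equation}
where the $k_\alpha^\delta$ are bounded in $L^1_{\rm loc}$ and
\[
\nu^\delta=-\beta''(F^\delta)\Big(\tfrac1\e\sigma^\delta_{F^\delta}\nabla_pF^\delta\cdot\nabla_pF^\delta+\delta|\nabla_{x,p}F^\delta|^2\Big)\geq0.
\]
Testing \eqref{ab} with a cutoff bounds $\nu^\delta$ in $L^1_{\rm loc}$. By \eqref{aH}, $\delta\nx\beta(F^\delta)\to0$ in $L^2_{\rm loc}$. After localization, \eqref{ab} therefore has the form \eqref{avg}, with $l<4/3$ and $N$ large. So the momentum averages of $\beta(F^\delta)$ are relatively compact in $L^1_{\rm loc}$. By equi-integrability, the same holds for $F^\delta$.

If $\rho(t,x)>0$, then $\sigma_F(p)$ is positive definite for every $p$, by \eqref{phi}. By monotone convergence and compactness of $\{|p|\leq r\}$, the sets
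\[
\Omega_k=\big\{(t,x)\in\mathcal Q:\ \sigma_F^{1/k}(p)\geq\tfrac2kI\ \text{ for }|p|\leq r\big\}
\]
increase to $\mathcal Q\cap\{\rho>0\}$. Convergence of averages gives $\sigma^{1/k}_{F^\delta}\to\sigma^{1/k}_F$ in $L^1(\mathcal Q;C(\overline{B_r}))$. Hence $\sigma^\delta_{F^\delta}\geq\frac1kI$ on $\Omega_k\times B_r$, except for $(t,x)$ in a set whose measure tends to $0$.

Use the bound on $\nu^\delta$ for a renormalization that is uniformly concave on the support of $\beta'$. It shows that $\nabla_p\beta(F^\delta)$ is bounded in $L^2$ on the set where this ellipticity holds. On $\{\rho=0\}$, we have $F^\delta\to0$ in $L^1$. Thus, as $\delta\to0$, $\beta(F^\delta)$ is uniformly close in $L^1_{\rm loc}$ to its mollifications in $p$, and these are relatively compact. It follows that $F^\delta\to F$ strongly in $L^1(\mathcal Q\times\R^3)$.

\textbf{Passage to the Limit:} Condition (W1) is linear. For (W4), drop $\nu^\delta\geq0$ from \eqref{ab} and use \eqref{coef}.

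For (W2), let $G^\alpha$ and $R^{\alpha\nu}$ be weak-$*$ limits of $G^\alpha_\delta$ and $T_\delta^{\alpha\nu}-T^{\alpha\nu}$, and pass to the limit in \eqref{aT}. The measure $R^{\alpha\nu}$ is the limit of
\[
\Theta^{\alpha\nu}(E^\delta-E,B^\delta-B)+\int_{|p|>r}\frac{p^\alpha p^\nu}{p^0}F^\delta\ud p
\]
as $\delta\to0$ and then $r\to\infty$. It therefore satisfies the inequalities in (W2).

For (W3), apply Fatou's lemma to the entropy on $\{|p|\leq r\}$. On $\{|p|>r\}$ use
\[
F\log(F/\mu)-F+\mu\geq\vartheta p^0F-\mu e^{\vartheta p^0},\qquad0<\vartheta<1.
\]
Let $r\to\infty$ and then $\vartheta\to1$. This shows that every weak limit of $\en_\delta$ is at least $\en+R^{00}$. Along a subsequence, $F^\delta(t,x,\cdot)\to F(t,x,\cdot)$ in $L^1$ for a.e. $(t,x)$. On compact subsets of $\{p\neq q\}$, we have $\Phi_\delta=\Phi$ for small $\delta$. Hence $\dd(F)\leq\liminf\dd_\delta(F^\delta)$ a.e. Multiplying the integrated form of \eqref{aH} by a non-negative test function of $t$ and passing to the limit gives (W3). \qed

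\end{document}
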